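\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\title[Long-time averaging on manifolds and in domains]{Long-time averaging for nonlinear Schr\"odinger equations on compact manifolds and in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Consider the Schr\"odinger equation with a small Hamiltonian nonlinearity
\[\frac{d}{dt}u+i(-\triangle u+V(x)u)=-i\epsilon\nabla_u g(\epsilon,x,u)\]
on a closed Riemannian manifold of any dimension, or in a bounded domain of dimension at most three. Let $V$ be typical for a Gaussian measure of finite smoothness. We prove that for every $M$ the solutions which have enough time derivatives at $t=0$ exist for $|t|\leqslant\epsilon^{-M}$, and that all their actions remain almost constant. Neither a condition on the geometry nor an a-priori estimate is assumed. The proof combines two results. The first is that the spectrum of $-\triangle+V$ is almost surely Diophantine on every compact manifold. The second is an abstract averaging theorem which needs the nonlinearity to be smooth in a single function space. It also gives almost global existence for nonlinear Klein--Gordon equations in every smooth bounded domain of dimension at most three, for almost every mass.
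\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a smooth compact connected Riemannian manifold of dimension $d$, with or without boundary. For a real potential $V$ put $A_V=-\triangle+V(x)$, with the Dirichlet condition if $\partial X\ne\emptyset$. We study the linear equation
\begin{equation}\label{ls}
\frac{d}{dt}u+iA_Vu=0
\end{equation}
and its Hamiltonian perturbation
\begin{equation}\label{nls}
\frac{d}{dt}u+iA_Vu=-i\epsilon\nabla_ug(\epsilon,x,u),\qquad 0<\epsilon\leqslant1 .
\end{equation}
Here $g$ is a smooth real function on $[0,1]\times X\times\mathbb C$, and $\nabla_u$ is the gradient in $\mathbb C=\mathbb R^2$. We assume that $\nabla_ug(\epsilon,x,0)=0$ and that each function $\partial_\epsilon^kg(0,x,u)$ is a polynomial in $u,\bar u$. This covers small polynomial nonlinearities such as $\epsilon|u|^2u$. After the scaling $u\to\epsilon u$ it also covers small solutions for any smooth density $g=O(|u|^3)$.

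Let $\lambda_1\leqslant\lambda_2\leqslant\cdots$ be the eigenvalues of $A_V$, and let $\zeta_1,\zeta_2,\dots$ be real eigenfunctions, orthonormal for the product $\langle u,v\rangle=\mathrm{Re}\int u\bar v\,dx$. If $u=\sum v_j\zeta_j$, the actions $I_j(u)=\frac12|v_j|^2$ are integrals of (\ref{ls}). For $X=\mathbb T^d$ and rationally independent $\lambda_j$, the averaging theorem of Huang \cite{H14} describes the motion of the actions under a perturbation for $t\lesssim\epsilon^{-1}$, provided that the solution obeys an a-priori bound. For a Hamiltonian perturbation the averaged equation is trivial. The question is then how long the solution exists and the actions stay in place.

Fix $\sigma=[d/4]+1$, let $V\in C^{2\sigma}(X)$, and take for the phase space
\[\cH=\Big\{u:\ \|u\|^2=\sum_j(1+|\lambda_j|)^{2\sigma}|v_j|^2<\infty\Big\}.\]
This is $H^{2\sigma}(X)$ if $X$ is closed, and $H^2\cap H^1_0$ if $\partial X\neq\emptyset$ and $d\leqslant3$. In both cases (\ref{nls}) has the form
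\begin{equation}\label{abs}
\frac{d}{dt}u+iAu=\epsilon F(\epsilon,u),\qquad u(0)=u_0,
\end{equation}
where $F$ is a smooth map of $\cH$ to itself. Solutions are understood in the mild sense. Their time derivatives $u_k$ at $t=0$ are found from $u_0$ by the recursion
\begin{equation}\label{jets}
u_{k+1}=-iAu_k+\epsilon F_k(u_0,\dots,u_k),\quad
F_k=\frac{d^k}{dt^k}F\Big(\epsilon,\sum_{l\leqslant k}\frac{t^l}{l!}u_l\Big)\Big|_{t=0}.
\end{equation}
We call $u_0$ \emph{$(K,R)$-regular} if $u_0,\dots,u_K$ belong to $\cH$ and have norms at most $R$. These are the usual compatibility conditions of order $K$. Any finite combination of eigenfunctions is $O(\epsilon)$-close to such data (Lemma \ref{lem-data}).

The potential is random in an open set $\cO$. We allow two cases:
\begin{itemize}
\item[(a)] $X$ is arbitrary and $\cO=X\setminus\partial X$;
\item[(b)] $X\subset\mathbb R^d$ and $\cO=\{x\in X:0<\mathrm{dist}(x,\partial X)<\delta_0\}$, with any small $\delta_0$.
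\end{itemize}
A Gaussian measure $\mu$ on $C^n(X)$, $n\geqslant2$, is \emph{admissible} if for some $m_0$ its Cameron--Martin norm satisfies
\[\|w\|_\mu\leqslant C\|w\|_{C^{m_0}},\qquad w\in C_0^\infty(\cO).\]
An example is the law of
\begin{equation}\label{example}
V=V_0+\chi\sum_{k\geqslant1}k^{-a}\xi_ke_k .
\end{equation}
Here $V_0$ and $\chi$ are smooth, $\chi$ is a non-zero constant on $\cO$, the $e_k$ form an eigenbasis of the Laplacian on a closed manifold containing $X$, the $\xi_k$ are independent standard Gaussian variables, and $a$ is large enough for convergence in $C^n$.

Our main result is the following.

\begin{theorem}\label{th-nls}
Let $X$ be closed, or let $d\leqslant3$. Let $\mu$ be an admissible measure on $C^{2\sigma}(X)$. For any $M\geqslant1$ and $0<\theta\leqslant\frac12$ there is $K$ with the following property. For $\mu$-almost every $V$ and every $R$ there are $\epsilon_0,C>0$ such that, if $\epsilon\leqslant\epsilon_0$ and $u_0$ is $(K,R)$-regular, then the solution of (\ref{nls}) exists in $\cH$ for $|t|\leqslant\epsilon^{-M}$ and
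\begin{equation}\label{main}
\sum_{j\geqslant1}(1+|\lambda_j|)^{2\sigma}\,|I_j(u(t))-I_j(u_0)|\leqslant C\epsilon^{1-\theta},\qquad|t|\leqslant\epsilon^{-M}.
\end{equation}
\end{theorem}

In particular, weak disorder in a thin layer along the wall of a domain is enough.

\begin{corollary}\label{cor}
Let $X\subset\mathbb R^d$, $d\leqslant3$, and let $V$ be given by (\ref{example}) in case (b). Then almost surely the following holds. For every smooth $u_0$ with support disjoint from that of $\chi$, and all $M$ and $\theta$ as above, estimate (\ref{main}) is valid once $\epsilon$ is small.
\end{corollary}

Theorem \ref{th-nls} follows from two independent results. The first is spectral, and holds in every dimension, with or without boundary.

\begin{theorem}\label{th-dio}
Let $\mu$ be admissible. For every $r$ there is $\tau_r$ such that for $\mu$-almost every $V$ and some $\gamma_r=\gamma_r(V)>0$,
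\begin{equation}\label{dio}
\Big|\sum_{j=1}^Ns_j\lambda_j\Big|\geqslant\gamma_rN^{-\tau_r}
\end{equation}
for all $N$ and all $s\in\mathbb Z^N$ with $0<\sum|s_j|\leqslant r$.
\end{theorem}

The second concerns equation (\ref{abs}) in an abstract complex Hilbert space. Let $A$ be self-adjoint, with an orthonormal eigenbasis $\{\zeta_j\}$ and eigenvalues $\lambda_1\leqslant\lambda_2\leqslant\cdots$ such that $\lambda_j\geqslant j^{c}$ for some $c>0$ and all large $j$. Define $I_j$ and $\cH$ as above, now with any $\sigma\geqslant0$. We assume:
\smallskip

\noindent{\bf Assumption A} {\it (weak non-resonance). The set $\mathbb N$ is divided into finite intervals $\beta$, called clusters, on each of which $\lambda_j$ varies by at most a fixed constant. For every $r$ there are $\gamma_r,\tau_r>0$ such that (\ref{dio}) holds whenever $\sum|s_j|\leqslant r$ and $\sum_{j\in\beta}s_j\neq0$ for some cluster $\beta$.}
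\smallskip

\noindent{\bf Assumption B} {\it (Hamiltonian perturbation). We have $F=-i\nabla P$ for a smooth real function $P(\epsilon,u)$. The map $F:[0,1]\times\cH\to\cH$ is smooth, and each of its derivatives is bounded on bounded sets. Each $\partial_\epsilon^kF(0,\cdot)$ is a polynomial map.}
\smallskip

Denote $J_\beta=\sum_{j\in\beta}I_j$ and $a_\beta=1+\max_{j\in\beta}|\lambda_j|$.

\begin{theorem}\label{th-abs}
Let Assumptions A and B hold. For any $M\geqslant1$ and $0<\theta\leqslant\frac12$ there is $K$, and then for any $R$ there are $\epsilon_0,C>0$, such that the following holds. If $\epsilon\leqslant\epsilon_0$ and $u_0$ is $(K,R)$-regular, then the solution of (\ref{abs}) exists in $\cH$ for $|t|\leqslant\epsilon^{-M}$ and satisfies there
\begin{equation}\label{main-abs}
\sum_\beta a_\beta^{2\sigma}\,|J_\beta(u(t))-J_\beta(u_0)|\leqslant C\epsilon^{1-\theta}.
\end{equation}
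The number $K$ depends only on $M,\theta,\sigma,c$, the exponents $\tau_r$ and the degrees in Assumption B.
\end{theorem}

This theorem also applies to the Klein--Gordon equation
\begin{equation}\label{kg}
\partial_t^2U-\triangle U+mU=f(x,U),\qquad U|_{\partial X}=0,
\end{equation}
where $f$ is smooth and real, and $f(x,U)=O(U^2)$. No random potential is needed here.

\begin{theorem}\label{th-kg}
Let $d\leqslant3$ and $\partial X\ne\emptyset$. For almost every $m>0$ and every $M$ there is $K$ such that the following holds for any $R$ and all small $\epsilon$. Suppose that the derivatives $\partial_t^kU(0)$, $0\leqslant k\leqslant K$, computed from the initial data by (\ref{kg}), belong to $H^2\cap H^1_0$ and have norms at most $R\epsilon$. Then the solution exists for $|t|\leqslant\epsilon^{-M}$, and there
\[\|U(t)\|_{H^2}+\|\partial_tU(t)\|_{H^1}\leqslant C\epsilon .\]
This applies to the data $(\epsilon U_0,\epsilon U_1)$ for all smooth $U_0,U_1$ vanishing near $\partial X$.
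\end{theorem}

Averaging for $t\lesssim\epsilon^{-1}$ was extended to resonant potentials in \cite{HKM15}. Times $\epsilon^{-M}$ have been reached by Birkhoff normal forms: in dimension one \cite{Bam03,BG06}, on Zoll manifolds \cite{BDGS07}, and on flat tori \cite{BG06,BFG20,BFM24}. For Schr\"odinger equations with a potential in dimension $d\geqslant2$ these works use convolution potentials. Bernier and Gr\'ebert \cite{BG22} control the low actions of solutions in the energy space, for multiplicative potentials and boundary conditions if $d=1$, and for convolution potentials if $d=2$. Rational independence of the $\lambda_j$ for typical $V$, without a lower bound, goes back to Kappeler and Kuksin \cite{KK95}; see also \cite{H14,MS10}.

The closest work is that of Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI}. They prove almost global existence on every closed manifold for Klein--Gordon equations, and for Schr\"odinger equations near the constant state. Assumption A is essentially their non-resonance condition. From \cite{BFG20,BBGI} we also take the idea of separating finitely many low modes from a tail whose $L^2$-norm is almost conserved. The abstract theorem of \cite{BBGI} needs the nonlinearity to preserve all the spaces $D(A^k)$, with tame and multilinear estimates. In general this fails if there is a boundary, or if $V$ has finite smoothness. Finite smoothness cannot be avoided in Theorem \ref{th-dio}: on the circle the spectral gaps of a $C^\infty$ potential decay faster than any power \cite{Ho63}. Theorem \ref{th-abs} drops these requirements by measuring regularity in time, as is customary for boundary value problems. To our knowledge Theorem \ref{th-kg} is the first almost global existence theorem for Klein--Gordon equations in general bounded domains.

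The results have three limitations. They concern Hamiltonian perturbations only. With a boundary, Theorems \ref{th-nls} and \ref{th-kg} are proved only for $d\leqslant3$. Finally, the number $K$ in Theorem \ref{th-nls} is large compared with the smoothness of $V$. So where $V$ is random, regularity of $u_0$ is a nonlinear compatibility condition, which a general smooth function does not satisfy.
\smallskip

\noindent{\bf Plan of the paper}. Section 1 gives a lower bound for the spacing of eigenvalues. In Section 2 we prove Theorem \ref{th-dio}. The key step shows that if $\sum s_j\lambda_j^p$ is almost stationary as a function of $V$, then so is $\sum s_j\lambda_j^{p+1}$. Section 3 contains a normal form, from which Theorem \ref{th-abs} is derived in Section 4. The remaining statements are proved in Section 5.

\section{Spectral properties of $A_V$}

In Sections 1 and 2 the measure $\mu$ is admissible. Constants in pointwise estimates may depend on $V$, but exponents never do. By Weyl's law and elliptic regularity, for $V\in C^2$ we have
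\begin{equation}\label{ell}
|\lambda_j|\leqslant Cj^2,\qquad\|\zeta_j\|_{C^1}+\|\zeta_j\|_{H^4}\leqslant Cj^{c_0},\qquad c_0=c_0(d).
\end{equation}
Let $\partial_w$ be the derivative with respect to $V$ in a real direction $w$. For a simple eigenvalue (see \cite{Kato}),
\begin{equation}\label{var}
\partial_w\lambda_j=\int w\zeta_j^2,\qquad\partial_w^2\lambda_j=-2\langle G_j(w\zeta_j),w\zeta_j\rangle,
\end{equation}
where $G_j=(A_V-\lambda_j)^{-1}$ on the orthogonal complement of $\zeta_j$, and $G_j\zeta_j=0$.

\begin{lem}\label{lem-obs}
For every $V\in C^2(X)$ we have $\inf_j\|\zeta_j\|_{L^2(\cO)}>0$.
\end{lem}
\begin{proof}
Only case (b) needs a proof. By unique continuation \cite{Ar57} no $\zeta_j$ vanishes on $\cO$, so we may take $\lambda=\lambda_j$ large. Let $\eta$ be smooth, zero near $\partial X$, and equal to one at distance at least $\delta_0/2$ from $\partial X$. Put $y=\eta\zeta_j$ and $h=(-\triangle-\lambda)y$. Rellich's identity
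\[\langle h,x\cdot\nabla y+\tfrac d2y\rangle=\|\nabla y\|_{L^2}^2\]
and Poincar\'e's inequality give $\|\nabla y\|_{L^2}\leqslant C\|h\|_{L^2}$. Hence
\[\lambda\|y\|_{L^2}^2=\|\nabla y\|_{L^2}^2-\langle h,y\rangle\leqslant C\|h\|^2_{L^2}.\]
Since $h=-Vy-[\triangle,\eta]\zeta_j$, Caccioppoli's inequality yields $\|h\|_{L^2}\leqslant C+C\sqrt\lambda\,\|\zeta_j\|_{L^2(\cO)}$. Thus $1\leqslant\|y\|_{L^2}+\|\zeta_j\|_{L^2(\cO)}\leqslant C\lambda^{-1/2}+C\|\zeta_j\|_{L^2(\cO)}$.
\end{proof}

Let $0\ne w\in C_0^\infty(\cO)$. Under $\mu$ we can write $V=V'+\xi w$, where $\xi$ is a Gaussian variable with variance $\|w\|_\mu^{-2}$, independent of $V'$ (see \cite{Bog98}). So the conditional density of $\mu$ on every line in the direction $w$ is at most $\|w\|_\mu$.

For small $\delta$ fix a family $\cB_\delta$ of at most $C\delta^{-d}$ functions $b\geqslant0$ with these properties. Each $b$ is supported in a ball of radius $\delta$ whose double lies in $\cO$, and $\|b\|_{C^k}\leqslant C_k\delta^{-k}$ for all $k$. The sum of the family is at most one, and equals one on $\cO$ outside a set of volume $C\delta$. For any real $\rho\in C^1(X)$,
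\begin{equation}\label{test}
\|\rho\|_{L^1(\cO)}\leqslant\sum_{b\in\cB_\delta}\Big|\int b\rho\Big|+C\delta\|\rho\|_{C^1}.
\end{equation}
Indeed, on each ball $\rho$ either has constant sign or is $O(\delta\|\rho\|_{C^1})$.

Denote $\ell_j=\lambda_{j+1}-\lambda_j$.

\begin{lem}\label{lem-gap}
There is $\tau_0$ such that almost surely, for all large $N$,
\begin{equation}\label{gap}
\ell_j\geqslant N^{-\tau_0},\qquad1\leqslant j\leqslant N .
\end{equation}
\end{lem}
\begin{proof}
We first show that the spectrum is almost surely simple. Each $\lambda_j$ is Lipschitz on every line. So at almost every $V$ all $\lambda_j$ are differentiable in each direction $w$ from a countable uniformly dense subset of $C_0^\infty(\cO)$. Suppose that $\lambda_j$ is the first of a group of equal eigenvalues. Its two one-sided derivatives are the least and the greatest eigenvalue of the form $\int w\zeta^2$ on the eigenspace. They coincide, so this form is scalar. Hence $\zeta_j\zeta_{j+1}=0$ and $\zeta_j^2=\zeta_{j+1}^2$ on $\cO$, which contradicts Lemma \ref{lem-obs}.

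Now put $\delta=N^{-2c_0-1}$ and $\eta=N^{-4}\delta^{d+m_0}$. Fix $j\leqslant N$, $b\in\cB_\delta$ and a line in the direction $b$. On this line $S_j=\lambda_1+\dots+\lambda_j$ is concave, being a minimum of affine functions, and has Lipschitz constant $j$. So its derivative is monotone, with total variation at most $2j$. By (\ref{var}), at points of simple spectrum
\[-\partial_b^2S_j=2\sum_{k\leqslant j<l}\frac{(\int b\zeta_k\zeta_l)^2}{\lambda_l-\lambda_k}\geqslant\frac2{\ell_j}\Big(\int b\zeta_j\zeta_{j+1}\Big)^2 .\]
Integrating along the lines and using Markov's inequality, we get
\begin{equation}\label{p1}
\mu\Big\{\ell_j\leqslant\eta^3,\ \Big|\int b\zeta_j\zeta_{j+1}\Big|\geqslant\eta\Big\}\leqslant j\eta\|b\|_\mu .
\end{equation}
Next, $\ell_j=S_{j+1}-2S_j+S_{j-1}$, so $\partial_b\ell_j$ has total variation at most $8j$. The line therefore splits into at most $Cj/\eta$ intervals, inside each of which $\partial_b\ell_j$ varies by at most $\eta/2$. If $|\partial_b\ell_j|\geqslant\eta$ somewhere in such an interval, then the part of it where $\ell_j\leqslant\eta^3$ has length at most $2\eta^2$. Thus
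\begin{equation}\label{p2}
\mu\Big\{\ell_j\leqslant\eta^3,\ \Big|\int b(\zeta_{j+1}^2-\zeta_j^2)\Big|\geqslant\eta\Big\}\leqslant Cj\eta\|b\|_\mu .
\end{equation}
The sum of (\ref{p1}) and (\ref{p2}) over $j$ and $b$ is $O(N^{-2})$. By the Borel--Cantelli lemma, almost surely none of these events occurs for large $N$. If then $\ell_j\leqslant\eta^3$, the inequality $\zeta_j^2\leqslant|\zeta_j\zeta_{j+1}|+|\zeta_{j+1}^2-\zeta_j^2|$ together with (\ref{test}) and (\ref{ell}) gives
\[\int_\cO\zeta_j^2\leqslant C\delta^{-d}\eta+C\delta N^{2c_0}\leqslant C/N .\]
For large $N$ this is impossible by Lemma \ref{lem-obs}. So (\ref{gap}) holds with $N^{-\tau_0}=\eta^3$.
\end{proof}

\section{Estimates for the small divisors}

Fix $r$. For $s\in\mathbb Z^N$ with $\sum|s_j|\leqslant r$ and for $0\leqslant p\leqslant r$, define
\[\Omega_p(V)=\frac1{p+1}\sum_js_j\lambda_j^{p+1},\qquad\rho_p=\sum_js_j\lambda_j^p\zeta_j^2 .\]
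Then $\Omega_0$ is the small divisor, and $\partial_w\Omega_p=\int w\rho_p$. We abbreviate $|\rho|_1=\|\rho\|_{L^1(\cO)}$. The phrase \emph{almost always} will mean: for almost every $V$, all sufficiently large $N$, and all such $s$ and $p$.

\begin{lem}\label{lem-anti}
Let $W_N\subset C_0^\infty(\cO)$ be non-random sets of at most $N^B$ functions, each with $\|w\|_{C^{m_0}}\leqslant N^B$. For every $a>0$ there is $a'$ such that almost always
\[|\partial_w^k\Omega_p|\leqslant N^{-a'}\ \Longrightarrow\ |\partial_w^{k+1}\Omega_p|\leqslant N^{-a},\qquad k=0,1,\quad w\in W_N .\]
\end{lem}
\begin{proof}
Let $\mathcal G_N$ be the set of $V$ which satisfy (\ref{gap}) and $\sup|V|\leqslant N$. By Lemma \ref{lem-gap} we may restrict ourselves to this set. For $V\in\mathcal G_N$ and $j\leqslant N$, the eigenvalue $\lambda_j(V+tw)$ is holomorphic and $O(N^2)$ in the disc $|t|\leqslant\frac14N^{-\tau_0-B}$. Consider $h=\partial_w^k\Omega_p$ as a function of the parameter $t$ on a line in the direction $w$. By Cauchy's estimates there is $B_1=B_1(B,r,\tau_0)$ such that $|h''|\leqslant N^{B_1}$ within distance $N^{-B_1}$ of any point of $\mathcal G_N$.

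Divide the line into intervals of length $l=\frac12N^{-B_1-a}$. Suppose that one of them contains a point of $\mathcal G_N$ where $|h'|>N^{-a}$. Then $|h'|\geqslant\frac12N^{-a}$ on the whole interval, so the part of it where $|h|\leqslant N^{-a'}$ has length at most $4N^{a-a'}$. The conditional density is unimodal, so the sum of its maxima over all the intervals is at most $l^{-1}+3\|w\|_\mu$. Hence the implication fails on a subset of $\mathcal G_N$ of measure at most $CN^{a-a'}(N^{B_1+a}+N^B)$. There are $O(N^{r+B})$ choices of $s,p,k,w$. For large $a'$ the Borel--Cantelli lemma applies.
\end{proof}

Next we compute the second derivative of $\Omega_p$ in rapidly oscillating directions. Fix a finite atlas of $X$. In a chart with coordinates $x_1,\dots,x_d$, let $\psi$ be one of the functions $x_k$ or $x_k+x_l$ ($k<l$), and put $q=|\nabla\psi|^2>0$. For a real function $\phi\in C_0^\infty(\cO)$ supported in the chart, and $\kappa\geqslant1$, set
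\begin{equation}\label{dirs}
w_1=q\phi\cos\kappa\psi,\qquad w_2=q\phi\sin\kappa\psi .
\end{equation}

\begin{lem}\label{lem-hess}
There is $c_1=c_1(r,d,\tau_0)$ such that, if (\ref{gap}) holds, then
\begin{multline*}
\Big|\sum_js_j\lambda_j^p\int\frac{\phi^2}{q}(\nabla\psi\cdot\nabla\zeta_j)^2\Big|
\leqslant\kappa^4\,|\partial_{w_1}^2\Omega_p+\partial_{w_2}^2\Omega_p|\\
+C\|\phi\|_{C^4}^2\big(\kappa^2|\rho_p|_1+\kappa^{-1}N^{c_1}\big).
\end{multline*}
\end{lem}
\begin{proof}
Fix $j\leqslant N$ and drop this index. In this proof $O(\kappa^{-k})$ stands for a quantity bounded by $C\kappa^{-k}$ times a fixed power of $N$ and times $\|\phi\|_{C^4}$ (for functions, in $L^2$) or $\|\phi\|_{C^4}^2$ (for numbers).

Let $T=A_V-\lambda$ and $D=2\nabla\psi\cdot\nabla+\triangle\psi$. The operator $D$ is real and antisymmetric, and
\[e^{-i\kappa\psi}\,T\,e^{i\kappa\psi}=\kappa^2q-i\kappa D+T .\]
Define
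\[f_0=\phi\zeta,\qquad f_1=iq^{-1}Df_0,\qquad f_2=q^{-1}(iDf_1-Tf_0),\]
\[h=e^{i\kappa\psi}qf_0,\qquad y=e^{i\kappa\psi}(\kappa^{-2}f_0+\kappa^{-3}f_1+\kappa^{-4}f_2).\]
By (\ref{ell}) the function $y$ lies in the domain of $A_V$, and $y=O(\kappa^{-2})$. Also $Ty=h+e$, where
\[e=e^{i\kappa\psi}\big(\kappa^{-3}(Tf_1-iDf_2)+\kappa^{-4}Tf_2\big)=O(\kappa^{-3}).\]
Since $GT$ is the orthogonal projection along $\zeta$ and $\|G\|\leqslant N^{\tau_0}$, we obtain
\[\langle Gh,h\rangle=\langle Ty,y\rangle-2\langle GTy,e\rangle+\langle Ge,e\rangle=\langle h,y\rangle+O(\kappa^{-5}).\]
The function $f_1$ is purely imaginary, so
\[\langle h,y\rangle=\kappa^{-2}\int q\phi^2\zeta^2+\kappa^{-4}\Big(\int q^{-1}(Df_0)^2-\langle Tf_0,f_0\rangle\Big).\]
Here $\langle Tf_0,f_0\rangle=\int|\nabla\phi|^2\zeta^2$ and $Df_0=2\phi\nabla\psi\cdot\nabla\zeta+\zeta D\phi$. We expand the square and integrate by parts in the mixed term, using $2\zeta\nabla\zeta=\nabla\zeta^2$. The expression in brackets becomes
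\[4\int\frac{\phi^2}q(\nabla\psi\cdot\nabla\zeta)^2+\int\phi_1\zeta^2 ,\]
where $\phi_1$ does not depend on $j$, is supported in $\cO$, and satisfies $|\phi_1|\leqslant C\|\phi\|_{C^2}^2$. As $G$ is real, (\ref{var}) gives $\partial_{w_1}^2\lambda+\partial_{w_2}^2\lambda=-2\langle Gh,h\rangle$. Therefore
\begin{multline}\label{hess}
\partial_{w_1}^2\lambda+\partial_{w_2}^2\lambda=-8\kappa^{-4}\int\frac{\phi^2}q(\nabla\psi\cdot\nabla\zeta)^2\\
-2\int(\kappa^{-2}q\phi^2+\kappa^{-4}\phi_1)\zeta^2+O(\kappa^{-5}).
\end{multline}
Finally,
\[\partial_w^2\Omega_p=\sum_js_j\Big(\lambda_j^p\,\partial_w^2\lambda_j+p\lambda_j^{p-1}\Big(\int w\zeta_j^2\Big)^2\Big).\]
For $w=w_1,w_2$, three integrations by parts show that $(\int w\zeta_j^2)^2=O(\kappa^{-6})$. It remains to multiply (\ref{hess}) by $\kappa^4s_j\lambda_j^p$ and to sum over $j$.
\end{proof}

\begin{proposition}\label{prop-rec}
For every $a>0$ there is $a'$ such that almost always
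\begin{enumerate}
\item[(i)] if $|\Omega_0|\leqslant N^{-a'}$, then $|\rho_0|_1\leqslant N^{-a}$;
\item[(ii)] if $p<r$ and $|\rho_p|_1\leqslant N^{-a'}$, then $|\rho_{p+1}|_1\leqslant N^{-a}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\delta=N^{-a-2r-2c_0-1}$ and $\eta=\delta^{d+1}N^{-a}$. By (\ref{ell}) and (\ref{test}), to get $|\rho_p|_1\leqslant N^{-a}$ for large $N$ it suffices to show that $|\int b\rho_p|\leqslant C\eta$ for all $b\in\cB_\delta$. Since $\int b\rho_0=\partial_b\Omega_0$, item (i) follows from Lemma \ref{lem-anti}.

For (ii) we use the eigenvalue equation in the form
\[\lambda_j\int b\zeta_j^2=\int b|\nabla\zeta_j|^2+\int\big(Vb-\tfrac12\triangle b\big)\zeta_j^2 .\]
It implies that
\begin{equation}\label{step}
\Big|\int b\rho_{p+1}\Big|\leqslant\Big|\sum_js_j\lambda_j^p\int b|\nabla\zeta_j|^2\Big|+C\delta^{-2}|\rho_p|_1 .
\end{equation}
The doubled ball of $b$ lies in a chart. There the tensors $d\psi\otimes d\psi$ form a basis of the symmetric $2$-tensors. Expanding the metric in this basis, we get
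\[b|\nabla\zeta|^2=\sum_\psi\frac{b_\psi}{|\nabla\psi|^2}(\nabla\psi\cdot\nabla\zeta)^2 ,\]
where each $b_\psi$ is $b$ times a fixed smooth function. Let $\tilde b$ be a cut-off at scale $\delta$, supported in the doubled ball and equal to one on the support of $b$. Then $b_\psi=\phi_+^2-\phi_-^2$ with $\phi_\pm=\frac12(b_\psi\pm\tilde b)$, and $\|\phi_\pm\|_{C^k}\leqslant C_k\delta^{-k}$.

We apply Lemma \ref{lem-hess} to these functions, with $\kappa=N^{c_1}\delta^{-8}\eta^{-1}$. Its last term is then at most $C\eta$. The corresponding directions (\ref{dirs}) are not random, and their number and $C^{m_0}$-norms are bounded by a power of $N$. For each of them $|\partial_w\Omega_p|\leqslant C|\rho_p|_1\leqslant CN^{-a'}$. If $a'$ is large, Lemma \ref{lem-anti} shows that almost always $|\partial_w^2\Omega_p|\leqslant\kappa^{-4}\eta$. Increasing $a'$, we also have $\delta^{-8}\kappa^2|\rho_p|_1\leqslant\eta$. So the right-hand side of (\ref{step}) is at most $C\eta$.
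\end{proof}

\begin{proof}[Proof of Theorem \ref{th-dio}]
Let $a=r(\tau_0+2)+1$. We use Proposition \ref{prop-rec} $r$ times, choosing the exponents from the last step to the first. This gives $\tau_r$ such that almost always
\[|\Omega_0|\leqslant N^{-\tau_r}\ \Longrightarrow\ |\rho_p|_1\leqslant N^{-a}\quad\text{for }0\leqslant p<r .\]
Suppose that $|\Omega_0|\leqslant N^{-\tau_r}$ and $s_k\ne0$. Let $\pi(\lambda)=\sum_{p<r}\pi_p\lambda^p$ be the product of the factors $\lambda-\lambda_j$ over all $j\neq k$ with $s_j\ne0$. Then
\[s_k\pi(\lambda_k)\zeta_k^2=\sum_{p<r}\pi_p\rho_p,\qquad|\pi_p|\leqslant CN^{2r},\qquad|\pi(\lambda_k)|\geqslant N^{-r\tau_0}.\]
Hence $\int_\cO\zeta_k^2\leqslant C/N$, which contradicts Lemma \ref{lem-obs} for large $N$. Thus (\ref{dio}) holds with $\gamma_r=1$ for $N\geqslant N_0(V)$. Since $\mathbb Z^N\subset\mathbb Z^{N_0}$ for $N<N_0$, it holds for all $N$ with $\gamma_r=N_0^{-\tau_r}$.
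\end{proof}

\section{Normal form for equation (\ref{abs})}

In Sections 3 and 4 we work under Assumptions A and B. We pass to the equivalent norm $\|u\|^2=2\sum_\beta a_\beta^{2\sigma}J_\beta(u)$ in $\cH$, and write $\|u\|_0^2=\sum|v_j|^2$. The group $e^{-itA}$ preserves both norms. Its Hamiltonian is $H_0=\frac12\langle Au,u\rangle$.

Let $\mathcal P$ be the space of real polynomials $Q$ on $\cH$ whose gradient is a continuous polynomial map $\cH\to\cH$. Put
\[|Q|=\sup_{\|u\|\leqslant1}\|\nabla Q(u)\|,\qquad\{Q,Q'\}=\langle\nabla Q,-i\nabla Q'\rangle .\]
For polynomials of bounded degree, $\nabla Q$ and its derivatives are bounded by $C|Q|$ on any fixed ball. The Hessians are symmetric, so
\[\nabla\{Q,Q'\}=d\nabla Q\,(-i\nabla Q')+d\nabla Q'\,(i\nabla Q),\qquad|\{Q,Q'\}|\leqslant C|Q||Q'| .\]
The \emph{frequency} of a monomial $\prod v_j^{k_j}\bar v_j^{l_j}$ is $\sum(k_j-l_j)\lambda_j$. We call $Q$ \emph{$\alpha$-resonant} if, on every finite-dimensional coordinate subspace, it contains only monomials whose frequencies are less than $\alpha$ in modulus.

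\begin{lem}\label{lem-hom}
For $Q\in\mathcal P$ and $\alpha>0$ there are $\bar Q,S\in\mathcal P$, of degree at most that of $Q$, such that $\bar Q$ is $\alpha$-resonant and
\[\{H_0,S\}=\bar Q-Q,\qquad|\bar Q|\leqslant C|Q|,\qquad|S|\leqslant C\alpha^{-1}|Q| .\]
\end{lem}
\begin{proof}
For real $h\in L^1(\mathbb R)$ put $Q_h=\int h(t)\,Q\circ e^{-itA}\,dt$. Then $|Q_h|\leqslant\|h\|_{L^1}|Q|$. Fix a real even Schwartz function $h$ with $\int h=1$ whose Fourier transform is supported in $(-1,1)$. Let
\[h_0(t)=\alpha h(\alpha t),\qquad h_1(t)=\int_{-\infty}^th_0-\mathbf 1_{t>0}.\]
Then $\|h_1\|_{L^1}=C/\alpha$, and $h_1'$ is $h_0$ minus the Dirac mass. Set $\bar Q=Q_{h_0}$ and $S=Q_{h_1}$. In $\bar Q$ a monomial of frequency $\omega$ is multiplied by $\hat h(\omega/\alpha)$, so $\bar Q$ is $\alpha$-resonant. Finally, $\{H_0,S\}=-\frac d{dt}S\circ e^{-itA}|_{t=0}=\bar Q-Q$.
\end{proof}

Let $\alpha=\epsilon^\theta$ and $\epsilon_1=\epsilon/\alpha\leqslant\epsilon^{1/2}$. For maps, $O(\delta)$ will mean a bound $C\delta$ on a given ball of $\cH$, for the map and for its derivatives up to any fixed order.

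\begin{lem}\label{lem-nf}
For every $L\in\mathbb N$ there is $r$, depending only on $L$ and the degrees in Assumption B, with the following property. On any given ball, for small $\epsilon$, there is a change of variables $v=\mathcal T(u)=u+O(\epsilon_1)$ which transforms (\ref{abs}) into
\begin{equation}\label{nf}
\frac d{dt}v+iAv=-i\nabla Z(v)+\cR(v).
\end{equation}
Here $Z\in\mathcal P$ is $\alpha$-resonant of degree at most $r$, $|Z|\leqslant C\epsilon$, and $\cR=O(\epsilon_1^L)$.
\end{lem}
\begin{proof}
We show by induction that after $k$ steps the vector field is that of a Hamiltonian $H_0+Z+Q$, plus a remainder $O(\epsilon_1^L)$. Here $Z,Q\in\mathcal P$ have degrees bounded independently of $\epsilon$, the polynomial $Z$ is $\alpha$-resonant, $|Z|\leqslant C\epsilon$ and $|Q|\leqslant C\epsilon\epsilon_1^k$. For $k=0$ this holds with $Z=0$, by Taylor's formula in $\epsilon$.

For the next step apply Lemma \ref{lem-hom} to $Q$. Then $|S|\leqslant C\epsilon_1^{k+1}$, so the Hamiltonian flow $\Phi^\vartheta$ of $S$ is $\mathrm{id}+O(\epsilon_1)$ for $|\vartheta|\leqslant1$. The substitution $\Phi^1$ transforms the Hamiltonian into
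\begin{equation}\label{new}
H_0+\int_0^1(\bar Q-Q)\circ\Phi^\vartheta\,d\vartheta+(Z+Q)\circ\Phi^1 .
\end{equation}
This rule is valid for mild solutions. Indeed, in the variables $e^{itA}u$ the equation is an ordinary differential equation in $\cH$. In these variables $\Phi^1$ is the time-one map of $S\circ e^{-itA}$, whose gradient is $C^1$ in $t$, so the usual formula for time-dependent canonical transformations applies.

Expand the compositions in (\ref{new}) in Lie series up to order $L$. We obtain $H_0+(Z+\bar Q)+Q'$ and a term with vector field $O(\epsilon_1^L)$. Here $Q'$ is a finite sum of iterated brackets of $Z$, $Q$ and $\bar Q$ with $S$, each containing $S$ at least once. So $|Q'|\leqslant C\epsilon\epsilon_1^{k+1}$. The old remainder stays $O(\epsilon_1^L)$. After $L$ steps we include the vector field of $Q$ in the remainder.
\end{proof}

\section{Proof of the averaging theorem}

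We now prove Theorem \ref{th-abs}, for $t\geqslant0$; negative times are treated in the same way. Put
\[M_1=(M+1)\sigma,\qquad M_2=2M_1+2M+2,\]
and fix an integer $L\geqslant2M_2$, so that $\epsilon_1^L\leqslant\epsilon^{M_2}$. Let $r\geqslant2$ be given by Lemma \ref{lem-nf}. Choose $0<a<\min(1,c\theta/\tau_r)$ and set
\[\Lambda=\epsilon^{-a},\qquad\Lambda'=2r\Lambda,\qquad K=[M_2/a]+1 .\]
The number $N$ of eigenvalues not exceeding $\Lambda'$ is $O(\Lambda^{1/c})$. So for small $\epsilon$
\begin{equation}\label{choice}
\gamma_rN^{-\tau_r}\geqslant\alpha .
\end{equation}
Call a cluster \emph{low} if it contains an eigenvalue not exceeding $\Lambda$, and \emph{high} otherwise. Low eigenvalues satisfy $|\lambda_j|\leqslant2\Lambda$, and high ones exceed $\Lambda$. We split $v=z+y$ into its low and high parts, and denote by $\Pi$ the projection $v\mapsto y$.

Let $u_0$ be $(K,R)$-regular. We apply Lemma \ref{lem-nf} on the ball $\|u\|\leqslant R+2$ and put $v(t)=\mathcal T(u(t))$. Until the end of the proof we consider only the interval $[0,t_*)$, with $t_*\leqslant\epsilon^{-M}$ maximal, on which the solution exists and $\|u(t)\|<R+1$.

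\begin{lem}\label{lem-str}
The polynomial $Z$ has the following properties.
\begin{enumerate}
\item[(i)] Its restriction to the low modes commutes with every $J_\beta$.
\item[(ii)] $\Pi\nabla Z(z)=0$.
\item[(iii)] The operator $\cL(z)=\Pi\,d\nabla Z(z)\,\Pi$ is complex linear and symmetric. Its matrix elements $\cL_{jk}$ vanish if $|\lambda_j-\lambda_k|\geqslant\Lambda'$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a monomial of $Z$. Suppose first that all its factors are low. By (\ref{choice}) and Assumption A, it has as many factors $v_j$ as $\bar v_j$ in each cluster. This gives (i).

Suppose next that it has one or two high factors. The low factors contribute at most $2(r-1)\Lambda$ to the frequency, so the high ones contribute less than $\Lambda'$ in modulus. If the high part is $v_j$, $v_jv_k$ or a conjugate of these, then all eigenvalues involved are below $\Lambda'$. The sum of the $s_j$ over the cluster of a high factor is then non-zero. This contradicts (\ref{choice}) and Assumption A. So the high part is $v_j\bar v_k$ with $|\lambda_j-\lambda_k|<\Lambda'$. Items (ii) and (iii) follow on finite-dimensional subspaces, and then in $\cH$ by continuity.
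\end{proof}

By (ii), we have $\Pi\nabla Z(v)=\mathcal M(v)y$ with $\mathcal M(v)=\int_0^1\Pi\,d\nabla Z(z+\vartheta y)\,d\vartheta=O(\epsilon)$. Therefore
\begin{equation}\label{tail}
\frac d{dt}y+iAy=-i\mathcal M(v)y+\Pi\cR(v),\qquad\|\mathcal M(v)y-\cL(z)y\|\leqslant C\|y\|^2 .
\end{equation}
The high part of $u_0$ itself need not be very small. The next lemma shows that it becomes so in the new variables. This is the only place where regularity of $u_0$ is used.

\begin{lem}\label{lem-init}
We have $\|y(0)\|\leqslant C\epsilon^{M_2}$.
\end{lem}
\begin{proof}
By (\ref{jets}), $Au_k\in\cH$ for $k<K$. A mild solution of a smooth semilinear equation is $C^1$ in time if its initial value is in the domain of the generator \cite[Theorem 6.1.5]{Pazy}. We apply this successively to the systems for $(u,\dot u,\dots,u^{(k)})$. It follows that $u$ is $C^K$ in $t$ with values in $\cH$, and $u^{(k)}(0)=u_k$. So $v$ is also $C^K$, and $\|v^{(k)}(0)\|\leqslant C$ for $k\leqslant K$.

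Put $\eta_k=\max_{l\leqslant k}\|y^{(l)}(0)\|$. We differentiate (\ref{tail}) up to $k<K$ times at $t=0$, and use $\|Ay\|\geqslant\Lambda\|y\|$. This gives
\[\Lambda\eta_k\leqslant\eta_{k+1}+C\epsilon\eta_k+C\epsilon^{M_2}.\]
Hence $\eta_k\leqslant2\Lambda^{-1}\eta_{k+1}+C\epsilon^{M_2}$. Since $\eta_K\leqslant C$, we get $\eta_0\leqslant C\Lambda^{-K}+C\epsilon^{M_2}\leqslant C\epsilon^{M_2}$.
\end{proof}

\begin{lem}\label{lem-tail}
For $0\leqslant t<t_*$ we have $\|y(t)\|\leqslant C\epsilon^{M+1}$.
\end{lem}
\begin{proof}
Let $y_n$, $n\geqslant0$, be the part of $y$ with $n\Lambda'\leqslant\lambda_j<(n+1)\Lambda'$. Define
\[E(y)^2=\sum_nw_n\|y_n\|_0^2,\qquad w_n=\big(\Lambda'(n+\epsilon^{-M})\big)^{2\sigma}.\]
For a high eigenvalue in the $n$-th block we have $\lambda_j\leqslant\Lambda'(n+\epsilon^{-M})\leqslant2\Lambda'\epsilon^{-M}\lambda_j$. Hence
\begin{equation}\label{equiv}
C^{-1}\|y\|\leqslant E(y)\leqslant C\epsilon^{-M_1}\|y\| .
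\end{equation}
The weights vary slowly: $0\leqslant w_{n+1}-w_n\leqslant C\epsilon^Mw_n$.

The linear flow preserves $E$. By Lemma \ref{lem-str} the operator $-i\cL$ is antisymmetric and couples only equal or adjacent blocks. So its contribution to $\frac d{dt}E^2$ is
\begin{equation}\label{comm}
2\sum_n(w_{n+1}-w_n)\langle y_{n+1},-i\cL y_n\rangle .
\end{equation}
The norm of $\cL$ in $\cH$ is at most $C\epsilon$. The eigenvalues in block $n+1$ exceed those in block $n$, so
\[|\langle y_{n+1},i\cL y_n\rangle|\leqslant C\epsilon\|y_{n+1}\|_0\|y_n\|_0 .\]
Thus (\ref{comm}) is at most $C\epsilon^{M+1}E^2$. Estimating the other terms of (\ref{tail}) by means of (\ref{equiv}), we obtain
\[\frac d{dt}E^2\leqslant CE\Big(\epsilon^{M+1}E+\epsilon^{-M_1}\big(E^2+\epsilon^{M_2}\big)\Big).\]
By Lemma \ref{lem-init}, initially $E\leqslant C\epsilon^{M_2-M_1}$. As long as $E\leqslant\epsilon^{M_1+M+1}$, the term $\epsilon^{-M_1}E^2$ is at most $\epsilon^{M+1}E$. Then Gronwall's inequality gives, for $t\leqslant\epsilon^{-M}$,
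\[E\leqslant C\epsilon^{M_2-M_1-M}=C\epsilon^{M_1+M+2}.\]
So for small $\epsilon$ the value $\epsilon^{M_1+M+1}$ is never reached, and the lemma follows from (\ref{equiv}).
\end{proof}

Let $\beta$ be a low cluster and $z_\beta$ the corresponding part of $v$. By (\ref{nf}) and Lemma \ref{lem-str}(i),
\[\frac d{dt}J_\beta(v)=\big\langle z_\beta,-i\big(\nabla Z(v)-\nabla Z(z)\big)+\cR(v)\big\rangle .\]
The Cauchy--Schwarz inequality and Lemma \ref{lem-tail} imply that
\[\sum_{\beta\ \mathrm{low}}a_\beta^{2\sigma}\Big|\frac d{dt}J_\beta(v)\Big|\leqslant C\big(\|y\|+\epsilon^{M_2}\big)\leqslant C\epsilon^{M+1}.\]
The high clusters carry the total weight $\frac12\|y\|^2$. Hence
\[\sum_\beta a_\beta^{2\sigma}|J_\beta(v(t))-J_\beta(v(0))|\leqslant C\epsilon,\qquad0\leqslant t<t_* .\]
Since $\|u-v\|\leqslant C\epsilon_1=C\epsilon^{1-\theta}$, this proves (\ref{main-abs}) for $t<t_*$. In particular $\|u(t)\|^2\leqslant R^2+C\epsilon^{1-\theta}$. The local existence time depends only on the norm, so for small $\epsilon$ we have $t_*=\epsilon^{-M}$, and the solution extends to $t=t_*$. Theorem \ref{th-abs} is proved.\qed

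\section{Application to Schr\"odinger and Klein--Gordon equations}

\subsection{The Schr\"odinger equation}
By Theorem \ref{th-dio}, for almost every $V$ Assumption A holds with one-point clusters and with exponents $\tau_r$ independent of $V$. By Weyl's law we may take $c=1/d$. Since $2\sigma>d/2$, the map $u\mapsto\nabla_ug(\epsilon,x,u)$ is smooth on $H^{2\sigma}(X)$, and its derivatives are bounded on bounded sets. If $\partial X\neq\emptyset$ and $d\leqslant3$, then $\sigma=1$. In this case the map preserves $H^2\cap H^1_0$, because $\nabla_ug(\epsilon,x,0)=0$. So Assumption B holds with $P=\int g\,dx$, and Theorem \ref{th-nls} follows from Theorem \ref{th-abs}.

In the setting of Corollary \ref{cor}, the potential is smooth near the support of $u_0$. Hence all the functions $u_k$ in (\ref{jets}) are smooth, supported in that set, and bounded in $\cH$ uniformly in $\epsilon$. Thus for every $K$ the datum $u_0$ is $(K,R)$-regular with some $R$, and the corollary follows.

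In the general case regular data are supplied by the next lemma.

\begin{lem}\label{lem-data}
Let Assumptions A and B hold, and let $\xi\in\cH$ satisfy $A^K\xi\in\cH$. There are $R$ and $C$ such that for every small $\epsilon$ there is a $(K,R)$-regular $u_0$ with $\|u_0-\xi\|\leqslant C\epsilon$.
\end{lem}
\begin{proof}
By Assumption A no eigenvalue is zero, so $A^{-1}$ is bounded in $\cH$. Put $u_K=(-iA)^K\xi$ and write (\ref{jets}) as the system
\[u_k=iA^{-1}\big(u_{k+1}-\epsilon F_k(u_0,\dots,u_k)\big),\qquad0\leqslant k<K .\]
For $\epsilon=0$ it is linear and triangular, with the solution $u_k=(-iA)^k\xi$. For small $\epsilon$ the contraction principle in $\cH^K$ gives a solution at distance $O(\epsilon)$ from this one.
\end{proof}

\subsection{The Klein--Gordon equation}
Let $\nu_j$ be the Dirichlet eigenvalues of $-\triangle$, and let $A=(-\triangle+m)^{1/2}$, so that $\lambda_j=(\nu_j+m)^{1/2}$. The function
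\[u=\epsilon^{-1}\big(A^{1/2}U+iA^{-1/2}\partial_tU\big)\]
satisfies (\ref{abs}) with
\[F(\epsilon,u)=i\epsilon^{-2}A^{-1/2}f\big(x,\epsilon A^{-1/2}\mathrm{Re}\,u\big).\]
This field is Hamiltonian, with $P=-\epsilon^{-3}\int\tilde f(x,\epsilon A^{-1/2}\mathrm{Re}\,u)\,dx$, where $\tilde f$ is the primitive of $f$ in $U$ vanishing at $U=0$. Take $\sigma=3/2$. Then $u\in\cH$ means that $U\in H^2\cap H^1_0$ and $\partial_tU\in H^1_0$. Since $d\leqslant3$ and $f=O(U^2)$, Assumption B holds. The hypothesis of Theorem \ref{th-kg} implies that $u(0)$ is $(K-1,CR)$-regular. For the data $(\epsilon U_0,\epsilon U_1)$ this hypothesis holds for every $K$, since all time derivatives at $t=0$ are smooth and vanish near $\partial X$.

It remains to check Assumption A. The argument is of the type used in \cite{Bam03,DS04}. Put $j$ and $j+1$ in the same cluster if $\nu_{j+1}-\nu_j\leqslant j^{-2}$. Then $\nu_j$ varies by less than $2$ on each cluster, and the clusters are finite. Let $m$ range over a compact interval in $(0,\infty)$. Consider
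\[h(m)=\sum_{k=1}^{n}\varsigma_k\lambda_{j_k},\qquad n\leqslant r,\quad\varsigma_k=\pm1,\quad j_k\leqslant N,\]
where the sum of the signs $\varsigma_k$ over some cluster is not zero. We claim that for large $N$
\begin{equation}\label{kg-der}
\max_{1\leqslant p\leqslant r}|h^{(p)}(m)|\geqslant N^{-6r}.
\end{equation}
Put $x_k=\varsigma_k/\lambda_{j_k}$. Then $C^{-1}N^{-1}\leqslant|x_k|\leqslant C$, and $h^{(p)}$ is a non-zero multiple of $\sum x_k^{2p-1}$. Suppose that (\ref{kg-der}) fails. Then the first $n$ power sums of $(x_k)$ and of $(-x_k)$ differ by $O(N^{-6r})$. By Newton's identities and Rouch\'e's theorem, there is a permutation $\pi$ with $|x_k+x_{\pi(k)}|\leqslant CN^{-6}$ for all $k$. Hence $\varsigma_{\pi(k)}=-\varsigma_k$ and $|\nu_{j_k}-\nu_{j_{\pi(k)}}|\leqslant CN^{-3}$. So $\pi$ preserves clusters and reverses signs, and the sum of signs over every cluster is zero. This contradiction proves (\ref{kg-der}).

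The derivatives $h',\dots,h^{(r+1)}$ are bounded uniformly in $N$. So the interval splits into $O(N^{6r})$ parts, on each of which one of $h',\dots,h^{(r)}$ exceeds $\frac12N^{-6r}$ in modulus. By the van der Corput estimate for sublevel sets, for $\tau>6r$,
\[\mathrm{meas}\{m:|h(m)|\leqslant N^{-\tau}\}\leqslant CN^{6r}N^{(6r-\tau)/r}.\]
There are $O(N^r)$ functions $h$. Taking $\tau$ large and applying the Borel--Cantelli lemma, we obtain Assumption A for almost every $m$. Now (\ref{main-abs}) bounds $\|u(t)\|$ for $|t|\leqslant\epsilon^{-M}$, and Theorem \ref{th-kg} follows.\qed

\begin{thebibliography}{99}
\bibitem{Ar57} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, J. Math. Pures Appl. 36 (1957).
\bibitem{Bam03} D. Bambusi, Birkhoff normal form for some nonlinear PDEs, Comm. Math. Phys. 234 (2003).
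\bibitem{BBGI} D. Bambusi, J. Bernier, B. Gr\'ebert and R. Imekraz, Almost global existence for Hamiltonian PDEs on compact manifolds, arXiv:2502.17969.
\bibitem{BDGS07} D. Bambusi, J.-M. Delort, B. Gr\'ebert and J. Szeftel, Almost global existence for Hamiltonian semilinear Klein--Gordon equations with small Cauchy data on Zoll manifolds, Comm. Pure Appl. Math. 60 (2007).
\bibitem{BFM24} D. Bambusi, R. Feola and R. Montalto, Almost global existence for some Hamiltonian PDEs with small Cauchy data on general tori, Comm. Math. Phys. 405 (2024).
\bibitem{BG06} D. Bambusi and B. Gr\'ebert, Birkhoff normal form for partial differential equations with tame modulus, Duke Math. J. 135 (2006).
\bibitem{BFG20} J. Bernier, E. Faou and B. Gr\'ebert, Long time behavior of the solutions of NLW on the $d$-dimensional torus, Forum Math. Sigma 8 (2020).
\bibitem{BG22} J. Bernier and B. Gr\'ebert, Birkhoff normal forms for Hamiltonian PDEs in their energy space, J. \'Ec. polytech. Math. 9 (2022).
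\bibitem{Bog98} V. Bogachev, \emph{Gaussian Measures}, American Mathematical Society, 1998.
\bibitem{DS04} J.-M. Delort and J. Szeftel, Long-time existence for small data nonlinear Klein--Gordon equations on tori and spheres, Int. Math. Res. Not. (2004).
\bibitem{Ho63} H. Hochstadt, Estimates on the stability intervals for Hill's equation, Proc. Amer. Math. Soc. 14 (1963).
\bibitem{H14} G. Huang, An averaging theorem for nonlinear Schr\"odinger equations with small nonlinearities, Discrete Contin. Dyn. Syst. 34 (2014).
\bibitem{HKM15} G. Huang, S. Kuksin and A. Maiocchi, Time-averaging for weakly nonlinear CGL equations with arbitrary potentials, Fields Inst. Commun. 75 (2015).
\bibitem{KK95} T. Kappeler and S. Kuksin, Strong non-resonance of Schr\"odinger operators and an averaging theorem, Physica D 86 (1995).
\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1976.
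\bibitem{MS10} P. Mason and M. Sigalotti, Generic controllability properties for the bilinear Schr\"odinger equation, Comm. Partial Differential Equations 35 (2010).
\bibitem{Pazy} A. Pazy, \emph{Semigroups of Linear Operators and Applications to Partial Differential Equations}, Springer, 1983.
\end{thebibliography}
\end{document}
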